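\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\wg}{\mathfrak{w}}
\newcommand{\e}{\varepsilon}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\Bi}{\operatorname{Bi}}

\begin{document}

\title{\bf The regularity threshold for the stabilization of semilinear waves under the geometric control condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
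Joly and Laurent proved that a damping satisfying the geometric control condition stabilizes the defocusing subcritical wave equation if the nonlinearity is analytic. We replace analyticity by membership of the Denjoy--Carleman class $M_n=n!\,\nu_1\cdots\nu_n$, under the condition $\sum n^{-1}\nu_n^{-2/3}=\infty$. Some of these classes are not quasianalytic. For nonlinearities $f(x,u)$ the condition is also necessary: when it fails, we construct an autonomous defocusing equation with a time-periodic solution that vanishes on a set satisfying the geometric control condition. In particular, stabilization can fail for smooth nonlinearities, and in every Gevrey class of order $s>1$.\\[3mm]
{\sc Key words:} damped wave equation, stabilization, unique continuation, Denjoy--Carleman classes, geometric control condition.\\
{\sc AMS subject classification:} 35B40, 35B60, 35L71, 93D20, 26E10.
\end{abstract}

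\section{Introduction}

We study the damped wave equation
\begin{equation}\label{eq}
\left\{\begin{array}{ll}
\Box u+\gamma(x)\partial_t u+\beta u+f(x,u)=0 & \text{in }\RR_+\times\Omega,\\
u=0 & \text{on }\RR_+\times\partial\Omega,\\
(u,\partial_t u)(0)\in H^1_0(\Omega)\times L^2(\Omega), &
\end{array}\right.
\end{equation}
with $\Box=\partial_t^2-\Delta$, in the geometric setting of Joly and Laurent \cite{JL}. Thus $\Omega$ is a smooth connected Riemannian manifold of dimension three, with or without boundary. It is compact, or a compact perturbation of $\RR^3$, or periodic. The constant $\beta\geq0$ makes $-\Delta+\beta$ coercive on $H^1_0(\Omega)$. The damping $\gamma\in L^\infty(\Omega)$ is non-negative. It is bounded below by a positive constant on an open set $\omega$ which contains the complement of a ball and satisfies the geometric control condition of \cite{RT,BLR}:
\begin{itemize}
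\item[\bf (GCC)] for some $L>0$, no generalized geodesic of length $L$ avoids $\omega$.
\end{itemize}
The nonlinearity is smooth, and it may depend on $x$ if $\Omega$ is compact. It is defocusing and subcritical: for some $p\in[1,5)$,
\begin{equation}\label{hyp-f}
uf(x,u)\geq0,\qquad |f|+|\nabla_xf|\leq C(1+|u|)^p,\qquad |\partial_uf|\leq C(1+|u|)^{p-1}.
\end{equation}
The energy
$$E(u)=\frac12\int_\Omega\big(|\partial_tu|^2+|\nabla u|^2+\beta u^2\big)+\int_\Omega\int_0^uf(x,s)\,ds$$
decreases at the rate $\int_\Omega\gamma|\partial_tu|^2$. The question is whether it decays exponentially, in the following sense:
\begin{itemize}
\item[\bf (ED)] for each $E_0$ there are $K,\lambda>0$ such that $E(u(0))\leq E_0$ implies $E(u(t))\leq Ke^{-\lambda t}E(u(0))$ for all $t\geq0$.
\end{itemize}

The main theorem of \cite{JL} gives (ED) for real analytic $f=f(u)$. To measure how far this hypothesis can be relaxed, we fix a sequence
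\begin{equation}\label{hyp-M}
M_n=n!\,\nu_1\nu_2\cdots\nu_n,\qquad 1\leq\nu_1\leq\nu_2\leq\dots,\qquad \nu_{2n}\leq C\nu_n .
\end{equation}
We say that $f$ is \emph{of class $\Cc^M$ in $u$} if, for every $R$ and $i$, there is $C$ such that
$$|\nabla_x^i\partial_u^nf(x,u)|\leq C^{n+1}M_n\qquad\text{for all }n\geq0,\ x\in\Omega,\ |u|\leq R.$$
The choice $\nu_n=1$ gives analytic functions, and $\nu_n=n^{s-1}$ gives the Gevrey class of order $s$. By the Denjoy--Carleman theorem, the class contains non-zero compactly supported functions exactly when $\sum1/(n\nu_n)<\infty$. Stabilization is governed by a different series.

\begin{theorem}\label{th1}
Assume that
\begin{equation}\label{cond}
\sum_{n\geq1}\frac1{n\,\nu_n^{2/3}}=+\infty .
\end{equation}
Let $\Omega$, $\beta$ and $\gamma$ be as above. If $f$ satisfies \eqref{hyp-f} and is of class $\Cc^M$ in $u$, then (ED) holds.
\end{theorem}

\begin{theorem}\label{th2}
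Assume that \eqref{cond} fails. Then there are a smooth metric on $\TT^3$, an open set $\omega$ satisfying (GCC), and a smooth real function $f(x,u)$ with the following properties.
\begin{itemize}
\item[i)] The function $f$ is of class $\Cc^M$ in $u$. It is odd and increasing in $u$, and linear in $u$ for large $|u|$. In particular, it satisfies \eqref{hyp-f}.
\item[ii)] The equation $\Box u+u+f(x,u)=0$ has a smooth real time-periodic solution $u\not\equiv0$ which vanishes on $\RR\times\omega$.
\end{itemize}
Hence, for $\beta=1$ and $\gamma=\mathbf 1_\omega$, Equation \eqref{eq} has a solution with constant positive energy, and (ED) fails.
\end{theorem}

\noindent Let us comment on these statements.\\
$\bullet$ Together they show that (GCC) implies (ED) for all $f(x,u)$ of class $\Cc^M$ satisfying \eqref{hyp-f} if and only if \eqref{cond} holds. For $\nu_n=\log^\sigma(n+2)$, the condition is $\sigma\leq3/2$. It fails for every Gevrey class of order $s>1$.\\
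$\bullet$ Theorem \ref{th1} covers all quasianalytic classes of the form \eqref{hyp-M}, but also the classes with $1<\sigma\leq3/2$, which contain cut-off functions. It applies for instance to $f(u)=(1-\chi(u))|u|^{p-1}u$ for any $p\in[1,5)$, where $0\leq\chi\leq1$ is such a cut-off, equal to $1$ near $0$. The model nonlinearity therefore only has to be changed on an arbitrarily small interval.\\
$\bullet$ The dependence on $x$ is used in an essential way in Theorem \ref{th2}. For $f$ independent of $x$, we prove that \eqref{cond} is sufficient, but not that it is necessary. We do not decide whether (ED) holds for every smooth $f(u)$ satisfying \eqref{hyp-f}, or for $|u|^{p-1}u$ itself when $p\notin\{1,3\}$.

\bigskip

Since the work of Dehman, Lebeau and Zuazua \cite{DLZ}, the only obstacle to (ED) in the subcritical case is unique continuation: one has to exclude non-zero solutions with $\partial_tu=0$ on $\RR\times\omega$. In \cite{JL}, such solutions are shown to be analytic in time by a theorem of Hale and Raugel \cite{HR}. The theorem of Tataru, Robbiano--Zuily and H\"ormander \cite{Ta,RZ,Ho97} then applies. The same paper deduces (ED) for a generic set of $\Cc^1$ nonlinearities. The method was extended to some trapping geometries in \cite{JL2}. Laurent and Loyola \cite{LL} obtained unique continuation in the optimal finite time, still for analytic $f$. To our knowledge, analyticity was the only regularity condition on $f$ known to suffice under (GCC) alone.

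For linear equations with time-dependent potentials, counterexamples to unique continuation go back to Kumano-go \cite{Ku}, Alinhac and Baouendi \cite{AB} and H\"ormander \cite{Ho00}. Counterexamples under (GCC) were found recently by Liao, L\"u and Zhang \cite{LLZ}, with smooth real potentials, and by Filippas, Laurent and L\'eautaud \cite{FLL}, with complex Gevrey potentials. These potentials depend on time and are obtained as quotients $-\Box u/u$, so they do not give an autonomous equation such as \eqref{eq}. M\'etivier's nonlinear counterexamples to Holmgren's theorem \cite{Me} do not concern wave operators.

\bigskip

The proof of Theorem \ref{th1} follows the plan of \cite{JL} and replaces its two central tools. The new unique continuation theorem allows any bounded potential, and asks for time regularity of the \emph{solution}. It is proved by logarithmic convexity, in the spirit of Agmon and Nirenberg \cite{AN}. The exponent $2/3$ is that of the Airy function: a wave of frequency $\Lambda$ loses a factor of about $\exp(-\Lambda d^{3/2})$ at distance $d$ behind a caustic.

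For Theorem \ref{th2}, we borrow from \cite{Ku,AB} the use of layers accumulating on a surface, and from \cite{LLZ,FLL} the idea of placing a local solution around each of finitely many convex obstacles. The local construction is different, because no division by $u$ is available. In each layer, a cubic term $b(x)u^3$ converts high-frequency free waves into low-frequency ones, and these cancel the waves that would otherwise reach $\omega$. Using high frequencies to cancel low-frequency errors is familiar from convex integration.

Section \ref{s-basic} collects the results of \cite{JL} that we need. Section \ref{s-ucp} contains the unique continuation theorem and Section \ref{s-reg} the time regularity. Theorem \ref{th1} is proved in Section \ref{s-th1}. The local counterexample is built in Section \ref{s-local} and made global in Section \ref{s-th2}. Section \ref{s-app} gives an application to control.

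\section{Notations and basic properties}\label{s-basic}

We write $U=(u,\partial_tu)$, $X=H^1_0\times L^2$, and $A(u,v)=(v,\Delta u-\beta u-\gamma v)$ with domain $X^1=(H^2\cap H^1_0)\times H^1_0$. A solution is \emph{complete} if it is defined for all $t\in\RR$. The following facts are Theorem 2.2 and Propositions 2.3, 4.3 and 4.4 of \cite{JL}. They do not use analyticity. The dependence of $f$ on $x$ is treated in Section 9.2 of that paper. Increasing $p$ if necessary, we assume $3<p<5$.

\begin{prop}[\cite{JL}]\label{p-basic}
\begin{itemize}
\item[i)] Equation \eqref{eq} is globally well posed in $X$. On sets of bounded energy, $E(u)$ is equivalent to $\|U\|_X^2$, and $\|u\|_{L^{2p/(p-3)}([0,T],L^{2p})}\leq C_T\|U(0)\|_X$.
\item[ii)] The semigroup $e^{tA}$ decays exponentially on $X$ and on $X^1$.
\item[iii)] If $(u_n)$ are solutions with bounded initial energies and $t_n\to+\infty$, then a subsequence of $U_n(t_n+\cdot)$ converges in $X$, locally uniformly in time, to a complete solution.
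\item[iv)] A complete solution of bounded energy is continuous and bounded with values in $X^1$.
\end{itemize}
\end{prop}

We set $\mu_n=n\nu_n$ and $m_n=M_n/n!$. By \eqref{hyp-M}, $\nu_n$ grows at most polynomially and
\begin{equation}\label{M1}
M_n\leq\mu_n^n,\qquad M_{n+1}\leq C^{n+1}M_n,\qquad \binom niM_iM_{n-i}\leq M_n .
\end{equation}
If $i_1+\dots+i_k=n$ with all $i_l\geq1$, the monotonicity of $(\nu_n)$ also gives
\begin{equation}\label{M2}
m_k\,m_{i_1}\cdots m_{i_k}\leq m_k\,\nu_1^k\,\nu_{k+1}\cdots\nu_n=\nu_1^k\,m_n .
\end{equation}
By condensation, \eqref{cond} is equivalent to $\sum_j\nu_{2^j}^{-2/3}=\infty$.

\section{Unique continuation for solutions of class $\Cc^M$ in time}\label{s-ucp}

\begin{theorem}\label{th-ucp}
Assume \eqref{cond}. Let $V\in L^\infty(\RR\times\Omega)$ be real, and let $v\in\Cc^\infty(\RR,H^2(\Omega))$ be a real solution of $\Box v+Vv=0$ such that
$$\sup_{t\in\RR}\|\partial_t^nv(t)\|_{H^2}\leq C^{n+1}M_n\qquad\text{for all }n\geq0 .$$
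If $v$ vanishes on $\RR\times O$ for some non-empty open set $O$, then $v\equiv0$.
\end{theorem}

\begin{proof}
Let $\overline B(x_0,R)$ be a ball in the interior of $\Omega$ on which normal coordinates are defined. Assume that $v=0$ on $\RR\times B(x_0,2r_-)$ for some small $r_->0$. We show that $v=0$ on $\RR\times B(x_0,R)$. Since $\Omega$ is connected, this is enough.

\medskip\noindent{\bf Step 1: a differential inequality.}
In polar coordinates the metric is $dr^2+g_r$ and the volume is $\rho\,dr\,d\theta$, where $d\theta$ is the standard measure of $S^2$. Let $A_r$ be the operator on $L^2(S^2,d\theta)$ associated with the form $\int|\nabla_\theta w|^2_{g_r}d\theta$. For $r_-\leq r\leq R$, the function $w=\rho^{1/2}v/\cosh t$ solves
$$\partial_r^2w=\partial_t^2w+A_rw+F,\qquad F=2\tanh(t)\,\partial_tw+V_1w,$$
with $V_1$ bounded. Norms and scalar products are now those of $L^2(\RR_t\times S^2)$. The trace theorem and \eqref{M1} give $\|\partial_t^nw(r)\|\leq C_0^{n+1}M_n$ uniformly in $r$. Set
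$$H=\|w\|^2,\quad P=\|\partial_rw\|^2,\quad T=\|\partial_tw\|^2,\quad a=\langle A_rw,w\rangle,\quad D=P+T-a .$$
An integration by parts in $t$ gives $\langle F,w\rangle=O(H)$. Hence
\begin{equation}\label{H2}
\tfrac12H''=P+a-T+O(H)=2P-D+O(H).
\end{equation}
Moreover, by \eqref{H2},
$$D'=2\langle F,\partial_rw\rangle-\langle(\partial_rA_r)w,w\rangle\leq C(P+a+T+H)\leq C_1H''+C(T+H).$$
These identities are justified by density, since $w\in H^2(\RR\times(r_-,R)\times S^2)$. We integrate from $r_-$ and get $D\leq C_1H'+CI$, where $I(r)=\int_{r_-}^r(T+H)$. For any real $\kappa$, the inequality $\|2\partial_rw-\kappa w\|^2\geq0$ reads $4P\geq2\kappa H'-\kappa^2H$. Therefore \eqref{H2} gives
\begin{equation}\label{convex}
H''-2\kappa H'+\kappa^2H\geq-2C_1H'-C(I+H).
\end{equation}

\noindent{\bf Step 2: the weight.}
Let $\nu(L)$, $L\geq1$, be affine on each $[2^j,2^{j+1}]$, with $\nu(2^j)=\nu_{2^{j+2}}$. Then $\nu(L)\geq\nu_{\lceil L\rceil}$ and $0\leq\nu'(L)\leq C\nu(L)/L$. For a constant $B\geq1$ to be chosen, set $\kappa(L)=BL\nu(L)^{2/3}$. Condition \eqref{cond} means that $\int^\infty dL/\kappa(L)=\infty$. Hence, for every $\tau\geq1$, the solution of
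$$\varphi'=-\kappa(\varphi),\qquad\varphi(R)=\tau$$
exists on the whole interval $[r_-,R]$. This is the only use of \eqref{cond}.

From now on, $\kappa$ and $\nu$ are evaluated at $\varphi(r)$, and constants are independent of $B$ and $\tau$. We have
$$\varphi(r)-\tau\geq\tau(R-r),\qquad \varphi''\geq\kappa^2/\varphi=B^2\varphi\,\nu^{4/3}.$$
For large $\tau$ we have $\kappa'/\kappa\leq1/2$ on $[\tau,\infty)$, so that
$$\int_s^Re^{\varphi}dr=\int_\tau^{\varphi(s)}\frac{e^L}{\kappa(L)}\,dL\leq\frac{2e^{\varphi(s)}}{\kappa(\varphi(s))} .$$
Since $(e^\varphi H)''=e^\varphi(H''-2\kappa H'+\kappa^2H+\varphi''H)$, we may multiply \eqref{convex} by $e^\varphi$ and integrate over $[r_-,R]$. Integrating the term $H'$ by parts, and using Fubini's theorem for the term $I$, we obtain
\begin{equation}\label{carl}
B^2\int\varphi\,\nu^{4/3}e^\varphi H\leq Ce^\tau+C\int\kappa\,e^\varphi H+C\int\frac T\kappa\,e^\varphi .
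\end{equation}

\noindent{\bf Step 3: use of the time regularity.}
By Plancherel's theorem, $T\leq\lambda^2H+\lambda^{2-2n}\|\partial_t^nw\|^2$ for all $\lambda>0$ and $n\geq1$. Take $n=\lceil\varphi(r)\rceil$ and $\lambda=eC_0\mu_n\leq C\varphi\nu$. Since $M_n\leq\mu_n^n$, we get
$$T/\kappa\leq C\varphi\,\nu^{4/3}\,(H+e^{-2\varphi}).$$
Also $\kappa\leq B\varphi\nu^{4/3}$, and $\varphi\nu^{4/3}e^{-\varphi}$ is bounded. For $B$ large, the terms containing $H$ on the right of \eqref{carl} are thus absorbed on the left. It remains that $\int e^{\tau(R-r)}H\,dr\leq C$ for all large $\tau$. Hence $H\equiv0$.
\end{proof}

\section{Smoothness and uniqueness of non-dissipative solutions}\label{s-reg}

Hale and Raugel \cite{HR} showed that compact trajectories inherit the $\Cc^k$ or analytic regularity of the nonlinearity. We prove the version that we need by the method of majorants. In this section, $f$ satisfies \eqref{hyp-f} and is of class $\Cc^M$ in $u$.

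\begin{prop}\label{p-reg}
A complete solution $u$ of bounded energy belongs to $\Cc^\infty(\RR,H^2)$, and $\sup_t\|\partial_t^nu(t)\|_{H^2}\leq C^{n+1}M_n$ for all $n$.
\end{prop}

\begin{proof}
The space $\mathfrak B=\{a\in L^\infty(\Omega),\ \nabla a\in L^6(\Omega)\}$ is a Banach algebra. It contains $H^2$ and acts boundedly on $H^1_0$ by multiplication. By Proposition \ref{p-basic} iv) and \eqref{M1},
$$\sup_t\|\partial_u^kf(\cdot,u(t))\|_{\mathfrak B}\leq C^{k+1}M_k .$$
By Proposition \ref{p-basic} ii), we have in $X^1$
\begin{equation}\label{duhamel}
U(t)=-\int_0^\infty e^{sA}\big(0,f(\cdot,u(t-s))\big)\,ds .
\end{equation}
Suppose that $U\in\Cc_b^{n-1}(\RR,X^1)$, which is true for $n=1$. Then $\partial_uf(\cdot,u)\in\Cc_b^{n-1}(\RR,\mathfrak B)$ and $\partial_tu\in\Cc_b^{n-1}(\RR,H^1_0)$, so $f(\cdot,u)\in\Cc_b^n(\RR,H^1_0)$. By \eqref{duhamel}, $U\in\Cc^n_b(\RR,X^1)$. Thus $U$ is smooth in time, and
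$$c_n:=\sup_t\big(\|\partial_t^nu\|_{H^2}+\|\partial_t^{n+1}u\|_{H^1}\big)\leq C\sup_t\|\partial_t^n[f(\cdot,u)]\|_{H^1}.$$
Fa\`a di Bruno's formula reads
$$\frac{\partial_t^n[f(\cdot,u)]}{n!}=\sum_{k=1}^n\frac{\partial_u^kf(\cdot,u)}{k!}\sum_{\substack{i_1+\dots+i_k=n\\ i_l\geq1}}\ \prod_{l=1}^k\frac{\partial_t^{i_l}u}{i_l!}.$$
The term $k=1$ is bounded in $H^1$ by $Cc_{n-1}/n!$. The other terms only involve $c_i$ with $i<n$. By \eqref{M2}, the numbers $y_n=c_n/M_n$ satisfy, for some $K$ and all $n\geq2$,
$$y_n\leq Ky_{n-1}+\sum_{k=2}^nK^k\sum_{i_1+\dots+i_k=n}y_{i_1}\cdots y_{i_k}.$$
By induction, $y_n$ is at most the $n$-th Taylor coefficient of the solution $Y(s)$, $Y(0)=0$, of
$$Y=y_1s+KsY+\sum_{k\geq2}K^kY^k .$$
This solution is analytic near $0$ by the implicit function theorem. Hence $y_n\leq C^{n+1}$.
\end{proof}

\begin{corollary}\label{c-uniq}
Assume \eqref{cond}. The only complete solution with constant energy is $u\equiv0$.
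\end{corollary}

\begin{proof}
We have $\gamma\partial_tu\equiv0$. So $v=\partial_tu$ vanishes on $\RR\times\omega$ and solves $\Box v+(\beta+\partial_uf(x,u))v=0$. By Proposition \ref{p-reg} and \eqref{M1}, Theorem \ref{th-ucp} applies and $v\equiv0$. The equation then gives $\int|\nabla u|^2+\beta u^2=-\int uf(x,u)\leq0$, so $u\equiv0$.
\end{proof}

\section{Proof of Theorem \ref{th1}}\label{s-th1}

We first show that the energy tends to zero uniformly on $\{E(u(0))\leq E_0\}$. Otherwise there are $\eta>0$ and solutions $u_n$ with $E(u_n(0))\leq E_0$ and $E(u_n(n^2))\geq\eta$. On one of the intervals $[in,(i+1)n]$, $0\leq i<n$, the solution $u_n$ loses at most $E_0/n$ of its energy. Let $t_n$ be the midpoint of that interval. Proposition \ref{p-basic} iii) yields a complete solution with constant energy at least $\eta$. This contradicts Corollary \ref{c-uniq}.

It remains to treat small solutions. By \eqref{hyp-f}, $f(x,u)=\partial_uf(x,0)u+O(u^2+|u|^p)$ with $\partial_uf(x,0)\geq0$. The linear damped equation with potential $\beta+\partial_uf(x,0)$ is exponentially stable. This is Proposition \ref{p-basic} ii) if $f$ does not depend on $x$, and the classical result of \cite{RT,BLR} if $\Omega$ is compact. Choose $T$ such that its flow at time $T$ has norm at most $1/4$. By Proposition \ref{p-basic} i), the remainder is $O(\|U(0)\|_X^2)$ in $L^1([0,T],L^2)$. Hence $\|U(T)\|_X\leq\frac12\|U(0)\|_X$ for small data. Iterating, and using the monotonicity of $E$ and its equivalence with $\|U\|_X^2$, we obtain (ED). \hfill$\square$

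\section{A nonlinear wave vanishing on one side of a timelike surface}\label{s-local}

In this section and the next, \eqref{cond} fails. In particular $\nu_n\to\infty$, and the class $\Cc^M$ contains cut-off functions. We may also assume that
\begin{equation}\label{slow}
\nu_n/n^{1/4}\ \text{ is non-increasing.}
\end{equation}
Indeed, $\tilde\nu_n=\min_{i\leq n}\nu_i(n/i)^{1/4}$ satisfies \eqref{hyp-M} and \eqref{slow} and defines a smaller class. Its series still converges, because $\tilde\nu_{2^j}^{-2/3}\leq2\sum_{i\leq j}2^{-(j-i)/6}\nu_{2^i}^{-2/3}$.

\subsection{Statement of the local result}

The weight $\wg(s)=\sum_{n\geq0}s^n/M_n$ is submultiplicative by \eqref{M1}. For an integer $L$, \eqref{slow} gives $\mu_L/\mu_i\leq(L/i)^{5/4}$ if $i\leq L$, while $\mu_L/\mu_i\leq L/i$ if $i>L$. So $\mu_L^n/M_n\leq e^{L/4}L^n/n!$ and
\begin{equation}\label{wbound}
\wg(\mu_L)\leq e^{2L}.
\end{equation}
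In particular, $\wg(s)=e^{o(s)}$ as $s\to\infty$.

Fix a flat two-dimensional torus $\Sigma$ with dual lattice $\Gamma$, and a number $r_0\in(0,1/2]$. Let $N$ be a large parameter. We use the Banach algebra $\Wc$ of series
$$z(t,\theta)=\sum_{k\in N\ZZ,\ \ell\in\Gamma}z_{k,\ell}\,e^{i(kt+\ell\cdot\theta)},\qquad\|z\|=\sum\wg(|k|+|\ell|)\,|z_{k,\ell}|<\infty .$$
The subspace $\Wc_o$ consists of the functions which are even in $t$ and satisfy $z(t+\pi/N)=-z(t)$. Only odd multiples $k$ of $N$ occur in them, and we call such a pair $(k,\ell)$ a \emph{mode}. On $\RR\times[-r_0,r_0]\times\Sigma$, consider a variant of Friedlander's model \cite{Fr},
$$P=\partial_t^2-\partial_r^2+(1-r)(4N^2-\Delta_\theta).$$
We have $P(J_*(r)\cos Nt)=0$, where
$$J_*(r)=\frac{\Ai\big((2N)^{2/3}(3/4-r)\big)}{\Ai\big((2N)^{2/3}(3/4-r_0/4)\big)} .$$

\begin{prop}\label{p-local}
There is $c>0$ such that, for all large $N$, there exist smooth real functions $b(r,\theta)$ and $z(t,r,\theta)$ with
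$$Pz+bz^3=0,\qquad z=0\ \text{ for }r\leq0 .$$
Moreover, $|b|\leq1$, $b$ is supported in $\{0\leq r<r_0/8\}$, $z\in\Cc^0([-r_0,r_0],\Wc_o)$, and
$$\sup_r\|z(r)-J_*(r)\cos Nt\|\leq e^{-cN}.$$
\end{prop}

In the proof, which fills the rest of this section, $C$ and $c$ are independent of $N$, of the mode, and of the index $j$ introduced below.

\subsection{Separation of variables}

For a mode $(k,\ell)$, set
$$m=(|\ell|^2+4N^2)^{1/2},\qquad Q(r)=(1-r)m^2-k^2,\qquad \zeta(r)=m^{-4/3}Q(r).$$
On this mode, $P$ acts as $-\partial_r^2+Q$. The homogeneous equation has the solutions
$$J(r)=\Ai(\zeta(r)),\qquad Y(r)=\pi m^{-2/3}\Bi(\zeta(r)),\qquad J'Y-JY'=1 .$$
We add the indices $k,\ell$ when needed. The functions $\Ai$ and $\Bi$ are bounded on $\RR_-$ and positive on $[-1,\infty)$. On $\RR_+$ they are comparable to $(1+\zeta)^{-1/4}\exp(\mp\frac23\zeta^{3/2})$, and on $[-1,\infty)$ their logarithmic derivatives are $O(1+|\zeta|^{1/2})$, see \cite[Chapter 11]{Ol}. Consequently,
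\begin{equation}\label{A1}
|J(r)Y(s)|\leq C\qquad\text{if }r\leq s,\text{ or if }Q(r)\leq0\text{ and }Q(s)\leq0 .
\end{equation}
If $s\geq0$ and $Q(s)\geq0$, we also have
\begin{gather}
0<J(r)\leq CJ(s)\,e^{-\int_r^s\sqrt Q}\ \ \text{ for }r\leq s,\qquad \sup|J|\leq CJ(s)\,e^{Q(s)^{3/2}/m^2},\label{A2}\\
J(s)Y(s)\geq\frac cm,\qquad \Big|\frac{J(r)}{J(s)}-1\Big|+\Big|\frac{Y(r)}{Y(s)}-1\Big|\leq Cm|r-s|\ \ \text{ if }m|r-s|\leq\frac12 .\label{A3}
\end{gather}

\subsection{The layers}

Let $\eta\in(0,1/2)$ be small and $B$ be large. We choose $\eta$ in Lemma \ref{l-control}, depending only on $\Gamma$, then $B$ in Lemma \ref{l-decay}, and $N$ last. For $j\geq1$, set
\begin{gather*}
L_j=3^{j-1}\lfloor10^{-4}r_0N\rfloor,\qquad \e_j=e^{-100L_j},\qquad \Lambda_j=\frac{\mu_{L_j}}{20},\qquad d_j=\Big(\frac{L_j}{\Lambda_j}\Big)^{2/3},\\
r_j=2B\sum_{i\geq j}d_i,\qquad \delta_j=e^{-\sqrt{L_j}},\qquad I_j=[r_j,r_j+\delta_j].
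\end{gather*}
Since $d_j=(20/\nu_{L_j})^{2/3}$ and \eqref{cond} fails, $r_1$ is finite and tends to $0$ as $N\to\infty$. Uniformly in $j$, we have $d_j\to0$ and $\Lambda_j/N\to\infty$, and
$$d_j\geq cL_j^{-1/6},\qquad L_j\leq\Lambda_jd_j,\qquad\Lambda_j\leq CL_j^{5/4},\qquad \wg(20\Lambda_j)\leq e^{2L_j}.$$
The layers $I_j$ are disjoint and contained in $(0,r_0/8)$. Let $\chi_j\geq0$ be a fixed bump function rescaled to $I_j$, with $\int\chi_j=1$.

A mode is called \emph{$j$-evanescent} if $Q(r_j)\geq0$. It is then $i$-evanescent for all $i>j$. If $y$ contains only such modes, its extension as a free wave is
$$\Ec_jy(r)=\sum y_{k,\ell}\,\frac{J_{k,\ell}(r)}{J_{k,\ell}(r_j)}\,e^{i(kt+\ell\cdot\theta)} .$$
For a source $F\in\Cc^0(I_j,\Wc_o)$, extended by zero, we define $G_jF$ mode by mode. Its kernel is $J(\min(r,s))Y(\max(r,s))$ for $j$-evanescent modes, and $\mathbf 1_{s<r}\big(Y(r)J(s)-J(r)Y(s)\big)$ for the others. Let $\Kc_jF=(G_jF)(r_j)$. It contains only $j$-evanescent modes, with coefficients $J_{k,\ell}(r_j)\int Y_{k,\ell}F_{k,\ell}$. By \eqref{A1},
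\begin{equation}\label{green}
PG_jF=F,\qquad\sup_r\|G_jF(r)\|\leq C\int\|F\|,\qquad G_jF=\Ec_j\Kc_jF\ \text{ for }r\leq r_j .
\end{equation}

Two finite sets of $j$-evanescent modes play a role:
\begin{align*}
\Ac_j&=\{0\leq Q(r_j)\leq\eta\Lambda_j^2d_j,\ \ m\leq\eta\Lambda_j\},\\
\Bc_j&=\{0\leq Q(r_j)\leq\Lambda_j^2d_j,\ \ \Lambda_j\leq m\leq3\Lambda_j\}.
\end{align*}
The modes of $\Ac_j$ decay too slowly as $r$ decreases, and have to be cancelled in $I_j$. Those of $\Bc_j$ will be used to cancel them. We denote by $\Pi_j$ the projection on the modes of $\Ac_j$.

\begin{lemma}\label{l-decay}
If $B$ is large enough, then
\begin{itemize}
\item[i)] $\sup_r\|\Ec_jy(r)\|\leq Ce^{L_j}\|y\|$ if $y$ has its modes in $\Bc_j$;
\item[ii)] $\|\Ec_j(1-\Pi_j)y(r)\|\leq C\e_{j+1}^{10}\|y\|$ for $r\leq r_{j+1}+\delta_{j+1}$, if $y$ has only $j$-evanescent modes.
\end{itemize}
\end{lemma}

\begin{proof}
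On $\Bc_j$ we have $Q(r_j)^{3/2}/m^2\leq\Lambda_jd_j^{3/2}=L_j$, so i) follows from \eqref{A2}. For ii), note that $r\leq r_j-Bd_j$ and $Q(s)=Q(r_j)+m^2(r_j-s)$. Hence $\int_r^{r_j}\sqrt Q$ is at least $B\sqrt\eta\,L_j$ if $Q(r_j)>\eta\Lambda_j^2d_j$, and at least $\frac23\eta B^{3/2}L_j$ if $m>\eta\Lambda_j$. We choose $B$ so that both quantities exceed $3000L_j$, and apply \eqref{A2}.
\end{proof}

\subsection{Control of the low modes}

We drop the index $j$ from $L,\e,\Lambda,d,\delta$. Let $\lambda\in[\Lambda,\Lambda+2N]$ be an odd multiple of $N$. The condition $(\lambda,\xi)\in\Bc_j$ defines an annulus of width at least $c\Lambda d$, so it holds for some $\xi\in\Gamma$. We have $|\xi|=(1+o(1))\Lambda$. The \emph{reference wave} of the layer is
$$W_j=\e^2\,\Ec_j\big(\cos(\lambda t)\cos(\xi\cdot\theta)\big).$$

\begin{lemma}\label{l-control}
If $\eta$ is small enough and $N$ is large, there is a real trigonometric polynomial $b_j(\theta)$ with $\|b_j\|\leq\e e^{3L}$ and the following property. The operator
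$$\Lc_jv=\Pi_j\Kc_j\big(3\chi_jb_jW_j^2\,\Ec_jv\big),$$
from the elements of $\Wc_o$ with modes in $\Bc_j$ to those with modes in $\Ac_j$, has a linear right inverse $S_j$ which preserves real functions and satisfies $\|S_j\|\leq\e^{-5}e^{3L}$.
\end{lemma}

\begin{proof}
For each odd multiple $k$ of $N$ in $(0,\eta\Lambda]$, let
$$A_k=\{\ell,\ (k,\ell)\in\Ac_j\},\qquad B_k=\{\ell,\ (2\lambda+k,\ell)\in\Bc_j\}.$$
We look for $v=\sum_kv_k(\theta)\cos((2\lambda+k)t)$, where $v_k$ has its frequencies in $B_k$.

\medskip\noindent{\bf Step 1: counting.}
The set $B_k$ consists of the points of $\Gamma$ in an annulus with radii in $[\Lambda,3\Lambda]$ and width at least $\Lambda d/6$. The set $A_k$ lies in an annulus or a disc, of outer radius at most $\eta\Lambda$ and area at most $2\pi\eta\Lambda^2d$. Choose an integer $q$ such that a fundamental cell of $q\Gamma$ has diameter between $\Lambda d/48$ and $\Lambda d/24$. Comparing areas, each coset of $q\Gamma$ in $\Gamma$ contains at least $c/d$ points of $B_k$ and at most $C(\eta/d+1)$ points of $A_k$. These constants depend only on $\Gamma$. We fix $\eta$ so that, for $N$ large, each coset has more points in $B_k$ than in $A_k$.

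\medskip\noindent{\bf Step 2: choice of $b_j$.}
Let $(e_1,e_2)$ be a basis of $\Gamma$. Define $x:q\Gamma\to\ZZ$ by $x(qn_1e_1+qn_2e_2)=n_1+n_*n_2$. We can choose the integer $n_*$, of order $1/d$, so that $1\leq|x(\ell)|\leq Cd^{-2}$ whenever $0<|\ell|\leq8\Lambda$. Set
$$h(\theta)=\sum_{\ell\in q\Gamma,\ 0<|\ell|\leq4\Lambda}\frac{e^{i\ell\cdot\theta}}{i\,x(\ell)},\qquad b_j(\theta)=2\e\,h(\theta)\,\frac{\cos^2(5\xi\cdot\theta)}{\cos^2(\xi\cdot\theta)} .$$
These are real trigonometric polynomials. The frequencies of $b_j$ are at most $13\Lambda$, and the sum of the moduli of its coefficients is at most $C\e d^{-2}$. So $\|b_j\|\leq\e e^{3L}$. Furthermore,
$$b_jW_j(r_j)^2=\e^5\cos^2(\lambda t)\,h(\theta)\,\big(1+\cos(10\xi\cdot\theta)\big).$$

\noindent{\bf Step 3: a Cauchy matrix.}
Let $\Lc^0$ be the operator obtained from $\Lc_j$ by replacing $\chi_j$ with the Dirac mass at $r_j$. The only term of $\cos^2(\lambda t)\cos((2\lambda+k)t)$ with frequency at most $\eta\Lambda$ is $\frac14\cos kt$. The function $hv_k\cos(10\xi\cdot\theta)$ has no frequency below $10|\xi|-7\Lambda>\Lambda$. Therefore, for $\ell\in A_k$, the coefficient of $\cos(kt)e^{i\ell\cdot\theta}$ in $\Lc^0v$ is
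$$\frac34\,\e^5\,(J_{k,\ell}Y_{k,\ell})(r_j)\sum_{\ell'\in B_k\cap(\ell+q\Gamma)}\frac{\widehat{v_k}(\ell')}{i\,x(\ell-\ell')} .$$
The system splits according to $k$ and to the coset. In one coset, we can write $x(\ell-\ell')=x_\ell-x_{\ell'}$. The integers $x_\ell$, for $\ell$ in the disjoint union of $A_k$ and $B_k$, are distinct and differ by at most $Cd^{-2}$. By Step 1 we can keep exactly as many unknowns as there are equations, say $n\leq C/d$. We obtain a square Cauchy matrix. By Cauchy's determinant formula it is invertible, and each entry of its inverse is a product of at most $2n$ differences of the $x_\ell$ divided by a non-zero integer. These entries are thus at most $(Cd^{-2})^{2n}$.

Since $d\geq cL^{-1/6}$, it follows from \eqref{A3} that $\Lc^0$ has a right inverse of norm at most $\e^{-5}\exp(L^{1/3})$, for the unweighted $\ell^1$ norms of the coefficients. For the same norms, \eqref{A1} and \eqref{A3} give
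$$\|\Lc_j-\Lc^0\|\leq C\e^5d^{-2}\Lambda\,e^{-\sqrt L}.$$
A Neumann series yields a right inverse of $\Lc_j$ of norm at most $2\e^{-5}\exp(L^{1/3})$. Passing to the norm of $\Wc$ costs a factor $\wg(6\Lambda)\leq e^{2L}$. Finally, $\Lc_j$ commutes with complex conjugation, so we may average this right inverse with its conjugate.
\end{proof}

\subsection{Proof of Proposition \ref{p-local}}

We look for a solution which equals $W_j+V_j+Z_j$ on $I_j$, where $V_j=\Ec_jv_j$. The unknowns are $v_j\in\Wc_o$, with modes in $\Bc_j$, and $Z_j\in\Cc^0(I_j,\Wc_o)$. We take them in the unit ball for the norm
\begin{equation}\label{ball}
\sup_j\ \max\Big(\e_j^{-3}\|v_j\|,\ \e_j^{-4}\sup_{I_j}\|Z_j\|\Big).
\end{equation}
The source in the $j$-th layer is
$$F_j=-\chi_jb_j(W_j+V_j+Z_j)^3=-\chi_jb_j\big(W_j^3+3W_j^2V_j\big)+R_j ,$$
which defines $R_j$. The wave $T_j$ transmitted through the first $j-1$ layers is defined by $T_1=J_*(r)\cos Nt$ and
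$$\tau_j=T_j(r_j)+W_j(r_j)+v_j+\Kc_jF_j,\qquad T_{j+1}=\Ec_j(1-\Pi_j)\tau_j .$$
By induction, $\tau_j$ contains only $j$-evanescent modes. We map $(v_j,Z_j)_j$ to
\begin{align*}
v_j^\sharp&=S_j\Pi_j\big(T_j(r_j)+\Kc_jR_j\big),\\
Z_j^\sharp&=\Big(T_j+\sum_{i>j}(W_i+V_i)+\sum_{i\geq j}G_iF_i\Big)\Big|_{I_j}.
\end{align*}

\noindent{\bf Existence of a fixed point.}
By Lemma \ref{l-decay} i), uniformly in $r$,
$$\|W_j\|\leq\e_j^2e^{4L_j},\qquad\|V_j\|\leq\e_j^3e^{2L_j}.$$
Since $R_j=-\chi_jb_j\big(3W_j^2Z_j+3W_j(V_j+Z_j)^2+(V_j+Z_j)^3\big)$, we deduce that
$$\int\|F_j\|\leq\e_j^7e^{16L_j},\qquad\int\|R_j\|\leq\e_j^9e^{12L_j}.$$
We claim that
\begin{equation}\label{Tsmall}
\|T_j(r)\|\leq\e_j^9\qquad\text{for }r\leq r_j+\delta_j .
\end{equation}
For $j=1$, \eqref{A2} gives $J_*(r)\leq Ce^{-Nr_0/8}$ when $r\leq r_0/8$. As $\wg(N)=e^{o(N)}$, the claim follows from the choice of $L_1$. If it holds for $j$, then $\|\tau_j\|\leq1$, and Lemma \ref{l-decay} ii) gives it for $j+1$.

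Using $\e_{j+1}=\e_j^3$, Lemma \ref{l-control} and \eqref{green}, we obtain
$$\|v_j^\sharp\|\leq C\e_j^4e^{15L_j}\leq\e_j^{7/2},\qquad\sup_{I_j}\|Z_j^\sharp\|\leq C\e_j^6e^{12L_j}\leq\e_j^{9/2}.$$
So the unit ball of \eqref{ball} is sent into the ball of radius $\e_1^{1/2}$. These estimates hold for complex unknowns, and each component of the map is holomorphic. By Cauchy's inequality, the map is a contraction of the ball of radius $1/2$. Its fixed point is real, because real unknowns have real images.

\medskip\noindent{\bf The fixed point gives a solution.}
The time frequencies of $W_j$, $v_j$ and $W_j^3$ exceed $\eta\Lambda_j$. Hence, at the fixed point,
$$\Pi_j\tau_j=\Pi_j\big(T_j(r_j)+\Kc_jR_j\big)-\Lc_jv_j=0 .$$
By \eqref{green} and induction on $j$, it follows that
\begin{equation}\label{telescope}
T_1+\sum_{i\leq j}(W_i+V_i+G_iF_i)=T_{j+1}\qquad\text{for }r\leq r_j .
\end{equation}
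Set
$$z=T_1+\sum_{j\geq1}(W_j+V_j+G_jF_j),\qquad b=\sum_{j\geq1}\chi_j(r)b_j(\theta).$$
The first series converges in $\Cc^0([-r_0,r_0],\Wc_o)$, and $\|z-T_1\|\leq\e_1\leq e^{-cN}$. By \eqref{telescope} and $Z_j=Z_j^\sharp$, we have $z=W_j+V_j+Z_j$ on $I_j$. Thus $Pz=\sum F_j=-bz^3$. Letting $j\to\infty$ in \eqref{telescope} and \eqref{Tsmall} shows that $z=0$ for $r\leq0$.

For each $n$, $\|\partial_r^n(\chi_jb_j)\|\leq C_n\delta_j^{-n-1}\e_je^{3L_j}$ tends to $0$ as $j\to\infty$. So $b$ is smooth, and $|b|\leq1$ for large $N$. Finally, $z$ is continuous in $r$ with values in the smooth functions of $(t,\theta)$. The equation expresses $\partial_r^2z$ in terms of $z$ and its derivatives in $(t,\theta)$, so $z$ is smooth. \hfill$\square$

\section{Proof of Theorem \ref{th2}}\label{s-th2}

\subsection{The geometry}

\begin{prop}\label{p-geom}
There are a smooth metric $g$ on $\TT^3$ and an open set $\omega$ satisfying (GCC) with the following property. The boundary of $\omega$ consists of finitely many tori, which have disjoint collars $[-r_0,r_0]\times\Sigma$ where
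$$g=dr^2+(1-r)^{-1}|d\theta|^2,\qquad\omega=\{r<0\},$$
and $(\Sigma,|d\theta|^2)$ is flat.
\end{prop}

\begin{proof}
Call a complete geodesic \emph{free} if it avoids $\omega$. By compactness, (GCC) holds if there is no free geodesic.

\medskip\noindent{\bf Step 1: cylinders in the flat torus.}
For $i=1,2,3$, cut $\TT=\RR/\ZZ$ into four consecutive open intervals with lengths proportional to $1,\,1,\,i+1,\,i+1$. Let $E_i$ be the union of the first and third, and $F_i$ the union of the other two. Both have measure $1/2$. The sets
$$E_1\times F_2\times\TT,\qquad\TT\times E_2\times F_3,\qquad F_1\times\TT\times E_3$$
are pairwise disjoint.

Every line $(x_1(t),x_2(t))$ of $\TT^2$ which is not parallel to an axis meets $E_1\times F_2$. Indeed, otherwise the sets $\{t,\ x_1(t)\in E_1\}$ and $\{t,\ x_2(t)\in F_2\}$, which have density $1/2$, are disjoint. The line then spends a time of density zero in the open set $F_1\times E_2$. Being equidistributed in its closure, it avoids that set. So $\{t,\ x_1(t)\in E_1\}$ and $\{t,\ x_2(t)\in E_2\}$ have the same components. This is impossible, since the ratio of the longest to the shortest component is $2$ for the first set and $3$ for the second. The two other pairs of coordinates are treated alike.

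In each rectangle of these cross-sections, take a relatively compact open oval with smooth boundary of positive curvature. If the ovals fill enough of the rectangles, they still meet all lines not parallel to an axis. For directions away from the axes, this follows by compactness. For directions close to an axis, it suffices that each oval contain the middle third of its rectangle.

Let $\omega$ be the union of the twelve cylinders over these ovals. Every free line of $\TT^3$ is parallel to an axis. The free lines parallel to the $x_3$-axis are those over four disjoint sets $R\setminus O$. Here $R$ is a closed rectangle bounded by the projections of the horizontal cylinders, and $O$ is the single oval it contains. The same description holds for the other axes.

\medskip\noindent{\bf Step 2: removing the free lines.}
Near $R\setminus O$, let $r$ be the signed Euclidean distance to $\partial O$, positive outside $O$. We choose a smooth function $h_3$ on $\TT^3$ which vanishes near the horizontal cylinders and which, near each $(R\setminus O)\times\TT$, has the form
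$$h_3=\phi_0(r)+\psi(x_3)\phi_1(r).$$
Here $\phi_0$ and $\phi_1$ are non-decreasing, with $\phi_0'+\phi_1'>0$. The function $\phi_0$ vanishes outside a thin neighbourhood of $\overline O$, and $\phi_1$ vanishes near $r=0$. The function $\psi\geq0$ is not identically zero, and is supported in an interval of heights which the closed horizontal cylinders do not meet. We define $h_1$ and $h_2$ in the same way.

For small $\e>0$, consider the metric $g^\e$ with Hamiltonian $\frac12\sum_i(1-\e h_i)\xi_i^2$. Near a vertical cylinder, with $s$ the arc length of $\partial O$ and $\kappa>0$ its curvature,
$$g^\e=dr^2+(1+\kappa(s)r)^2ds^2+(1-\e\phi_0(r))^{-1}dx_3^2 .$$
So near each component of $\partial\omega$ we have $g^\e=dr^2+g_r$, with $g_0$ flat and $\partial_rg_r$ positive definite.

If $\e$ is small, a free geodesic of $g^\e$ stays for all times, in phase space, close to one component of the set of free lines. Say that it is nearly vertical and stays close to $(R\setminus O)\times\TT$. Write $x'=(x_1,x_2)$ and fix $x_*'\in O$. Then
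\begin{align*}
\frac d{dt}\big[(x'-x_*')\cdot\xi'\big]&=\sum_{i=1}^2(1-\e h_i)\xi_i^2+\frac\e2\sum_{i=1}^3\big((x'-x_*')\cdot\nabla'h_i\big)\xi_i^2\\
&\geq\frac\e2\big((x'-x_*')\cdot\nabla'h_3\big)\xi_3^2 .
\end{align*}
By convexity, $(x'-x_*')\cdot\nabla'r\geq c>0$. So the right-hand side is non-negative, and it is at least $c\e$ during a fixed proportion of the time. This is absurd, because $(x'-x_*')\cdot\xi'$ is bounded. Hence $g^\e$ has no free geodesic. We now fix $\e$.

\medskip\noindent{\bf Step 3: the collars.}
For small $\delta$, let $0\leq\chi\leq1$ be supported in $\{|r|<\delta\}$ and equal to $1$ near $0$, with $|r\chi'|\leq\delta$. Replace $g_r$ by
$$\tilde g_r=\chi(r)(1-r)^{-1}g_0+(1-\chi(r))g_r .$$
As $\delta\to0$, the new metrics converge uniformly to $g^\e$, with bounded Christoffel symbols. They satisfy $\partial_r\tilde g_r\geq c\tilde g_r$ in a fixed collar, where unit speed geodesics therefore obey $\ddot r\geq c(1-\dot r^2)/2$. In a bounded time interval, a free geodesic thus spends a time $O(\sqrt\delta)$ in $\{r<\delta\}$, and elsewhere it is a geodesic of $g^\e$. If free geodesics existed for a sequence $\delta\to0$, they would accumulate on a free geodesic of $g^\e$. So (GCC) holds for small $\delta$. We choose $r_0$ so that $\chi=1$ on $[-r_0,r_0]$.
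\end{proof}

\subsection{Gluing the local solutions}

We apply Proposition \ref{p-local} in all the collars with the same large $N$. In a collar,
$$(\Box+q)\big((1-r)^{1/2}z\big)=(1-r)^{1/2}Pz,\qquad q=4N^2(1-r)-\frac3{4(1-r)^2}.$$
So $u_0=(1-r)^{1/2}z$ solves $\Box u_0+qu_0+\tilde bu_0^3=0$, with $\tilde b=b/(1-r)$. We extend $\tilde b$ by zero. We have
$$u_0=a\cos Nt+(1-r)^{1/2}\tilde z,\qquad a=(1-r)^{1/2}J_*,\qquad \sup_r\|\tilde z(r)\|\leq e^{-cN},$$
and $q=N^2+\Delta a/a$.

\medskip\noindent{\bf Step 1: extension of the main term.}
The Airy asymptotics show that $\log a$ and its first two derivatives are $O(N)$. We multiply $\log a$ by a fixed cut-off in $\{r\geq7r_0/8\}$, so that $a$ extends by $1$ to the rest of $\TT^3\setminus\omega$. There we redefine
$$q=N^2+\Delta a/a=N^2+\Delta\log a+|\nabla\log a|^2\geq N^2-CN .$$
Then $(\Box+q)(a\cos Nt)=0$ outside $\omega$, and $a\geq1/2$ for $r_0/4\leq r\leq r_0$. We extend $q$ smoothly to the rest of $\omega$ with $q\geq N^2/2$.

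\medskip\noindent{\bf Step 2: cutting off $\tilde z$.}
We cut off $\tilde z$ without creating an error near the times $(\pi/N)\ZZ$, at which $\partial_tu$ will vanish. For $r\geq r_0/8$, each coefficient of $\tilde z$ solves $y''=Qy$. With $s=|k|+|\ell|$, it therefore extends to an entire function, bounded by $Ce^{Cs\varrho}\sup|y|$ at distance $\varrho\leq1$ from $[r_0/8,r_0]$. Cauchy's inequality with $\varrho=n/(n+s)$ gives $|y^{(n)}|\leq C^{n+1}(n+s)^n\sup|y|$. Since $s^n\leq M_n\wg(s)$, all derivatives in $(t,r,\theta)$ satisfy
\begin{equation}\label{joint}
|\partial^\alpha\tilde z|\leq e^{-cN}C^{|\alpha|+1}M_{|\alpha|}\qquad\text{for }r\geq r_0/8 .
\end{equation}
Let $\chi(r)$ be a cut-off of class $\Cc^M$, equal to $1$ on $[r_0/5,2r_0/5]$ and supported in $(r_0/6,3r_0/5)$. For $|t|\leq\pi/(2N)$, let $z^0$ solve $Pz^0=0$ with Cauchy data $(\chi\tilde z|_{t=0},0)$. By finite speed of propagation, for large $N$,
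$$z^0=\tilde z\ \text{ if }r_0/4\leq r\leq r_0/3,\qquad z^0=0\ \text{ if }r\geq2r_0/3 .$$
Energy estimates and \eqref{joint} give $\|z^0\|_{\Cc^3}\leq N^Ce^{-cN}$.

The function $z^0$ is also of class $\Cc^M$ in $t$, in the sense of the introduction. Indeed, $P_0=P-\partial_t^2$ has affine coefficients, so \eqref{joint} and induction on $n$ give
$$|\partial^\alpha P_0^n(\chi\tilde z|_{t=0})|\leq C_N^{\,n+|\alpha|+1}M_{|\alpha|+2n}.$$
Now $\partial_t^{2n}z^0$ is the solution with data $((-P_0)^n(\chi\tilde z|_{t=0}),0)$, and the claim follows from the energy estimates and \eqref{M1}.

Take an even cut-off $\psi$ of class $\Cc^M$, equal to $1$ near $0$ and supported in $(-1,1)$. For $r\geq r_0/4$, set
$$z^\flat=\psi(Nt)z^0+(1-\psi(Nt))\chi\tilde z\qquad\text{if }|t|\leq\pi/(2N),$$
and extend it by $z^\flat(t+\pi/N)=-z^\flat(t)$. Define
$$u=\begin{cases}0&\text{in }\omega,\\ u_0&\text{for }0\leq r\leq r_0/4,\\ a\cos Nt+(1-r)^{1/2}z^\flat&\text{for }r_0/4\leq r\leq r_0,\\ a\cos Nt&\text{elsewhere.}\end{cases}$$
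This function is smooth, non-zero, even in $t$, and satisfies $u(t+\pi/N)=-u(t)$. The error
$$\mathcal R=-(\Box u+qu+\tilde bu^3)$$
has the same symmetries. It is supported in $\{r_0/3\leq r\leq2r_0/3\}$, where it equals $-(1-r)^{1/2}Pz^\flat$. It vanishes when $Nt$ lies in a fixed neighbourhood of $\pi\ZZ$. It is of class $\Cc^M$ in $t$, and $|\partial_t\mathcal R|\leq N^Ce^{-cN}$.

\medskip\noindent{\bf Step 3: the nonlinearity.}
Let $x$ belong to $\{r_0/4<r<3r_0/4\}$. The derivative $\partial_tz^\flat$ vanishes at $t=0$ and $t=\pi/N$, and $z^\flat$ is exponentially small in $\Cc^2$. Hence
$$\partial_tu(t,x)\leq-\tfrac N4\sin Nt\qquad\text{for }0\leq t\leq\pi/N .$$
So $t\mapsto u(t,x)$ is a bijection from $[0,\pi/N]$ onto $[-u(0,x),u(0,x)]$. We define $\Phi$ by
$$\Phi(x,u(t,x))=\mathcal R(t,x),$$
and set $\Phi(x,s)=0$ for all other values of $(x,s)$. By the symmetries of $u$ and $\mathcal R$, this identity holds for all $t\in\RR$, and $\Phi$ is odd in $s$.

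On the support of $\mathcal R$ we have $|\partial_tu|\geq cN$. Thus $\Phi$ is smooth and compactly supported, and $|\partial_s\Phi|\leq1$ for large $N$. The class $\Cc^M$ is stable under products, derivatives, composition and inversion of diffeomorphisms, with uniform bounds \cite{Ko,BM}. So $\Phi(x,\cdot)$ is of class $\Cc^M$ uniformly in $x$. By the chain rule, the same is true of each of its $x$-derivatives.

Finally, let $\vartheta$ be an even cut-off of class $\Cc^M$, equal to $1$ on $[-1,1]$, and set
$$f(x,s)=(q(x)-1)s+\tilde b(x)\,s^3\vartheta(s)+\Phi(x,s).$$
This function is of class $\Cc^M$ in $s$, odd in $s$ and linear for large $|s|$. For large $N$ we have $\partial_sf\geq N^2/2-C>0$. Since $|u|\leq1$ on the support of $\tilde b$, we get $\Box u+u+f(x,u)=0$. The solution $u$ is $2\pi/N$-periodic and vanishes on $\RR\times\omega$. Theorem \ref{th2} is proved. \hfill$\square$

\section{Application to control}\label{s-app}

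The global controllability theorem of \cite{JL} extends to the same classes.

\begin{corollary}
Let $\Omega$, $\beta$, $\omega$ and $f=f(u)$ be as in Theorem \ref{th1}. For every $R_0$, there is $T>0$ such that any two states of norm at most $R_0$ in $X$ are joined in time $T$ by a solution of $\Box u+\beta u+f(u)=g$, with $g\in L^\infty([0,T],L^2)$ vanishing outside $\omega$.
\end{corollary}

\begin{proof}
We argue as in \cite[Section 9.1]{JL}. By Theorem \ref{th1}, the feedback $g=-\mathbf 1_\omega\partial_tu$ brings the first state arbitrarily close to $0$, in a time depending only on $R_0$ and on the precision. Small states can be driven exactly to $0$ by \cite[Theorem 9.1]{JL}, which does not require analyticity. The same procedure, reversed in time, joins $0$ to the second state.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AN} S. Agmon and L. Nirenberg, Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space, Comm. Pure Appl. Math. 20 (1967).
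\bibitem{AB} S. Alinhac and M. S. Baouendi, A non uniqueness result for operators of principal type, Math. Z. 220 (1995).
\bibitem{BLR} C. Bardos, G. Lebeau and J. Rauch, Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary, SIAM J. Control Optim. 30 (1992). For interior damping: Un exemple d'utilisation des notions de propagation pour le contr\^ole et la stabilisation de probl\`emes hyperboliques, Rend. Sem. Mat. Univ. Politec. Torino (1988).
\bibitem{BM} E. Bierstone and P. Milman, Resolution of singularities in Denjoy--Carleman classes, Selecta Math. 10 (2004).
\bibitem{DLZ} B. Dehman, G. Lebeau and E. Zuazua, Stabilization and control for the subcritical semilinear wave equation, Ann. Sci. \'Ecole Norm. Sup. 36 (2003).
\bibitem{FLL} S. Filippas, C. Laurent and M. L\'eautaud, Invisible solutions for Schr\"odinger and wave equations II. Geometric control, arXiv:2612.30996.
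\bibitem{Fr} F. G. Friedlander, The wave front set of the solution of a simple initial-boundary value problem with glancing rays, Math. Proc. Cambridge Philos. Soc. 79 (1976).
\bibitem{HR} J. K. Hale and G. Raugel, Regularity, determining modes and Galerkin methods, J. Math. Pures Appl. 82 (2003).
\bibitem{Ho97} L. H\"ormander, On the uniqueness of the Cauchy problem under partial analyticity assumptions, in Geometrical Optics and Related Topics, Birkh\"auser, 1997.
\bibitem{Ho00} L. H\"ormander, A counterexample of Gevrey class to the uniqueness of the Cauchy problem, Math. Res. Lett. 7 (2000).
\bibitem{JL} R. Joly and C. Laurent, Stabilization for the semilinear wave equation with geometric control condition, Anal. PDE 6 (2013). Statements are numbered as in arXiv:1205.2459.
\bibitem{JL2} R. Joly and C. Laurent, Decay of semilinear damped wave equations: cases without geometric control condition, Ann. H. Lebesgue 3 (2020).
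\bibitem{Ko} H. Komatsu, The implicit function theorem for ultradifferentiable mappings, Proc. Japan Acad. Ser. A 55 (1979).
\bibitem{Ku} H. Kumano-go, On an example of non-uniqueness of solutions of the Cauchy problem for the wave equation, Proc. Japan Acad. 39 (1963).
\bibitem{LL} C. Laurent and C. Loyola, Global propagation of analyticity and unique continuation for semilinear waves, J. \'Ec. polytech. Math. 13 (2026), 1323--1387.
\bibitem{LLZ} Z. Liao, Q. L\"u and X. Zhang, Observability of wave equations with time- and space-dependent potentials: a counterexample under GCC and a positive criterion on the disk, arXiv:2610.25327.
\bibitem{Me} G. M\'etivier, Counterexamples to Holmgren's uniqueness for analytic non linear Cauchy problems, Invent. Math. 112 (1993).
\bibitem{Ol} F. W. J. Olver, Asymptotics and Special Functions, Academic Press, 1974.
\bibitem{RT} J. Rauch and M. Taylor, Exponential decay of solutions to hyperbolic equations in bounded domains, Indiana Univ. Math. J. 24 (1974).
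\bibitem{RZ} L. Robbiano and C. Zuily, Uniqueness in the Cauchy problem for operators with partially holomorphic coefficients, Invent. Math. 131 (1998).
\bibitem{Ta} D. Tataru, Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem, Comm. Partial Differential Equations 20 (1995).
\end{thebibliography}

\end{document}
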